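\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\ep{\varepsilon}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\D{\mathbb D}
\def\pa{\partial}
\def\vt{\vartheta}
\def\cS{\mathcal S}
\def\cO{\mathcal O}
\def\cI{\mathcal I}
\def\cA{\mathcal A}
\def\cV{\mathcal V}
\def\cL{\mathcal L}
\def\Id{\mathrm{Id}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Inverse scattering at fixed energy for the Newton equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Newton equation in a smooth potential on $\R^2$ that decays like $r^{-\alpha}$, $\alpha>0$. We prove that the scattering map at one sufficiently large energy determines the potential once its long range tail is given. No assumption of compact support, symmetry or analyticity is made, and the energy threshold depends only on $\alpha$ and on a weighted $C^k$ norm. For smooth short range potentials this proves the two-dimensional case of a conjecture of [Novikov, 1999]. The proof uses the scattering map to complete the twistor space of the Jacobi metric, and then applies analytic continuation along a foliation by holomorphic planes.
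\end{abstract}

\section{Introduction}

We study the motion of a particle of unit mass in the plane,
\begin{equation}
\ddot x(t)=-\nabla V(x(t)),\qquad x(t)\in\R^2,\label{newton}
\end{equation}
at a fixed value of the energy $E=\frac12|\dot x|^2+V(x)$. Write $\jb x=(1+|x|^2)^{1/2}$ and
\[
\|f\|_{\gamma,k}=\max_{|p|\le k}\ \sup_x\,\jb x^{\gamma+|p|}|\pa^pf(x)|.
\]
The potential is the sum of a long range part and a short range part, both real and smooth: for some $\alpha\in(0,1]$,
\begin{equation}
V=V^l+V^s,\qquad \|V^l\|_{\alpha,k}+\|V^s\|_{\alpha+1,k}<\infty\quad\text{for every }k.\label{decay}
\end{equation}

We use the scattering data of Jollivet \cite{Jo1}, which come from the forward theory of \cite{He,DG}. For large $|v|$, let $z_\pm(v,\cdot)$ be the solution of $\ddot z=-\nabla V^l(z)$ constructed in \cite{Jo1}, with $z_\pm(v,0)=0$ and $\dot z_\pm(v,t)\to v$ as $t\to\pm\infty$. If $E$ is large compared with the norms \eqref{decay} for $k=2$, then $|x(t)|^2$ is uniformly convex along every solution of energy $E$. Each such solution escapes in both directions, and
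\begin{equation}
x(t)=z_\pm(v_\pm,t)+x_\pm+o(1),\qquad t\to\pm\infty,\qquad |v_\pm|^2=2E.\label{asym}
\end{equation}
Every pair $(v_-,x_-)$ with $|v_-|^2=2E$ arises from exactly one solution. The scattering map at energy $E$ is $S_E(v_-,x_-)=(v_+,x_+)$. When $V^l=0$ one has $z_\pm(v,t)=tv$, and $S_E$ is the usual short range scattering map.

Novikov \cite{No} (for $V^l=0$) and Jollivet \cite{Jo1} recovered $V^s$ from the asymptotics of $S_E$ as $E\to\infty$. Our subject is the corresponding problem with a single energy:
\begin{equation}
\text{Given }V^l\text{ and given }S_E\text{ for one value of }E,\text{ find }V^s.\label{P}
\end{equation}
Some lower bound on $E$ is needed, since the particle never visits the set $\{V>E\}$. Our main result is the following.

\begin{theorem}\label{thm}
For every $\alpha\in(0,1]$ there exist an integer $k$ and a constant $C$ with the following property. Let $V_j=V^l+V_j^s$, $j=1,2$, satisfy \eqref{decay}, and let
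\[
E>C\big(\|V^l\|_{\alpha,k}+\|V_1^s\|_{\alpha+1,k}+\|V_2^s\|_{\alpha+1,k}\big).
\]
If $V_1$ and $V_2$ have the same scattering map $S_E$, then $V_1=V_2$. It is enough that $v_+$ and the component of $x_+$ orthogonal to $v_+$ be the same.
\end{theorem}

For short range potentials, uniqueness at a fixed large energy is Conjecture B of \cite{No}; see also the discussion in \cite{Jo2}. The conjecture was stated for $C^2$ potentials in dimension $n\ge2$. Theorem \ref{thm} proves it for smooth potentials in dimension two, where the problem is formally determined, and it allows a long range tail. We do not treat potentials that are only $C^2$, and we obtain no stability estimate. The quantum analogue of Theorem \ref{thm} is false: Grinevich and Novikov \cite{GrN} constructed small Schwartz potentials in the plane that are transparent at a fixed energy.

Earlier results on \eqref{P} restrict the potential near infinity. Potentials supported in a fixed ball were treated in \cite{No} by reduction to a boundary value problem solved in \cite{GN}. For compact support and $n\ge3$, see also \cite{SUV,Ni}. Potentials that are radial outside a fixed ball were treated in \cite{Jo2}. The preprint \cite{AL} concerns lens rigidity of compact non-trapping surfaces with convex boundary.

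Two obstacles separate these results from Theorem \ref{thm}. First, there is no boundary from which to start, and distant trajectories do not suffice even in the Born approximation. Indeed $\Re\,(x_1+ix_2)^{-n}$, $n\ge2$, has zero integral over every line that misses the origin. Second, conjugate points cannot be avoided by raising the energy, since asymptotically Euclidean metrics with sufficient decay and no conjugate points are flat \cite{GMT}. On a surface, conjugate points allow singularities to cancel in the X-ray transform \cite{MSU}. Thus the linearized problem is not a small perturbation of the Euclidean one.

Our proof uses the twistor space of a surface, in the form given by Bohr and Paternain \cite{BP}. Collapsing its boundary to the space of geodesics, and recovering points as holomorphic discs, are ideas of LeBrun and Mason \cite{LM}. Bohr, Monard and Paternain \cite{BMP1,BMP2} studied such collapsing maps and the rigidity of biholomorphisms for simple surfaces, and they suggested applying twistor spaces to rigidity of geodesic flows. Here we embed the twistor space in an almost complex $\C^2$ in such a way that the added part depends only on $S_E$. The structure fails to be integrable only in a convex wedge. The main step is to prove that such a structure is determined by the added part. For this we use a foliation by holomorphic curves in the spirit of \cite{Gr}. We propagate holomorphic extendability along its leaves, as in \cite{HT}, and across the edge of the wedge.

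In Section 2 we state the properties of this construction and the uniqueness theorem for it (Theorem \ref{thmJ}), and we deduce Theorem \ref{thm}. In Section 3 we derive Theorem \ref{thmJ} from four lemmas. Sections 4 to 7 contain the proofs of the lemmas.

\section{A complex structure attached to the scattering data}

\subsection{Notation and asymptotic data}

By \eqref{asym}, the hypothesis of Theorem \ref{thm} has the following consequence, which is all that we shall use.

\smallskip\noindent
(H) For every solution $x_1$ of energy $E$ for $V_1$, there are a solution $x_2$ of energy $E$ for $V_2$ and $t_0\in\R$ such that $x_1(t)-x_2(t)\to0$ as $t\to-\infty$ and $x_1(t)-x_2(t+t_0)\to0$ as $t\to+\infty$.
\smallskip

We fix a family of triples $(V^l,V_1^s,V_2^s)$ on which each of the norms \eqref{decay} is bounded. We shall prove that (H) implies $V_1=V_2$ when $E$ exceeds a constant depending on the family. This is enough. Indeed, suppose that Theorem \ref{thm} fails with $k=C=n$ for every large $n$. Multiplying the potentials and the energy by the same positive number only rescales time, so we may arrange that $E=n$ in the $n$-th counterexample. Its norms of order $n$ are then at most $1$, and these counterexamples form a bounded family.

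After decreasing $\alpha$, we assume that $\alpha\in(0,\frac12)$ is irrational. We put $\ep=1/E$, which is assumed small.

We identify $\R^2$ with $\C$, and we write $\T=\R/2\pi\mathbb Z$ and $\D=\{|\mu|\le1\}$. Let $\omega$ range over $\T$, $\D$ or $\C$. We write $f\in\cS^k$ if
\[
|\pa_x^p\pa_\omega^qf(x,\omega)|\le C_{pq}\jb x^{k-|p|}\quad\text{for all }p,q,
\]
with constants depending only on the family. For quantities indexed by $j=1,2$, the notation $f_j\in\cS_*^k$ means that $f_j\in\cS^k$ and $f_1-f_2\in\cS^{k-1}$.

A map $(x,\omega)\mapsto(x',\omega')$ is called \emph{small} if $x'-x\in\ep\cS^{1-\alpha}$ and $\omega'-\omega\in\ep\cS^{-\alpha}$. When $\omega\in\D$ we also require that it preserve the boundary. A small map is a proper local diffeomorphism of degree one, hence a diffeomorphism. Inverses and compositions of small maps are small, and composition with a small map preserves $\cS^k$. By the mean value theorem the same holds with $\cS_*$ in place of $\cS$ throughout. In that case we speak of a \emph{small pair} of maps.

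The paths of energy $E$ for $V_j$ are the geodesics of the Jacobi metric $e^{2\lambda_j}|dx|^2$, where $\lambda_j=\frac12\log(1-V_j/E)\in\ep\cS_*^{-\alpha}$. Put $\mathbf e(\vt)=(\cos\vt,\sin\vt)$ and $\mathbf e^\perp=\pa_\vt\mathbf e$. In Euclidean arclength the geodesics are the orbits on $\R^2\times\T$ of
\[
X_j=\mathbf e(\vt)\cdot\pa_x+\Theta_j\pa_\vt,\qquad \Theta_j=\mathbf e^\perp(\vt)\cdot\nabla\lambda_j(x)\in\ep\cS_*^{-1-\alpha}.
\]
We write $x_\parallel=x\cdot\mathbf e(\vt)$, $x_\perp=x\cdot\mathbf e^\perp(\vt)$ and $\nu=x_\parallel/\jb x$. The cylinder $G=\T\times\R$ will serve as the space of orbits.

\begin{lemma}\label{lem_data}
Assume {\rm(H)}. There are smooth fibrations $\gamma_j^\pm=(\theta_j^\pm,P_j^\pm):\R^2\times\T\to G$, whose fibres are the orbits of $X_j$, such that
\begin{equation}
\theta_j^\pm-\vt\in\ep\cS_*^{-\alpha},\qquad P_j^\pm-x_\perp\in\ep\cS_*^{1-\alpha}\qquad\text{on }\{\pm\nu\ge-\tfrac12\}.\label{data}
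\end{equation}
There is a small map $\Sigma$ of $G$, independent of $j$, with $\gamma_j^+=\Sigma\circ\gamma_j^-$.
\end{lemma}

Lemma \ref{lem_data} is proved in Section 4.

\subsection{The twistor space and its completion}

Let $Z=\R^2\times\D$, and let $w\in\C$ be the complex coordinate of $x$. We identify $\pa Z$ with $\R^2\times\T$ by $\mu=e^{i\vt}$. The field $\mu X_j$ extends holomorphically in $\mu$ as
\[
\Xi_j=\pa_{\bar w}+\mu^2\pa_w+\mu(\pa_{\bar w}\lambda_j-\mu^2\pa_w\lambda_j)\pa_\mu .
\]
The commuting fields $\Xi_j$ and $\pa_{\bar\mu}$ span the $(0,1)$ vectors of a complex structure on the interior of $Z$. We denote this complex surface by $Z_j$.

Let $Y=\C^2$, with coordinates $(\mu,Q)$ and standard structure $J_0$. Symbols on $Y$ are taken with respect to $Q$. For $\mu\ne0$ we write
\[
\mu=e^{i\theta},\qquad\theta=\vt+is,\qquad P=Q/\mu,\qquad m=\Im P/\jb P,\qquad d=(s^2+m^2)^{1/2}.
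\]
We identify $G$ with the totally real surface $\{s=m=0\}$, and we set
\[
\cO=\{s<-\tfrac12|m|\},\qquad \cI=\{s>-|m|\}\cup\{\mu=0\}.
\]
Thus $Y=\cO\cup\cI\cup G$. Define $\beta_0:Z\to Y$ by $\beta_0(w,\mu)=(\mu,(w-\mu^2\bar w)/2i)$. In the coordinates $(\theta,P)$ it is given by
\begin{equation}
P=x\cdot\mathbf e^\perp(\theta)=x_\perp\cosh s-ix_\parallel\sinh s.\label{flat}
\end{equation}
It maps $\pa Z$ onto $G$, and it maps the interior diffeomorphically onto $\{|\mu|<1\}$. It is holomorphic when the potential is zero.

We describe an almost complex structure $J$ on $Y$ that is close to $J_0$ by its Beltrami matrix $\mathbf a(J)$. By definition, the $(1,0)$ forms of $J$ are spanned by the components of $\omega-\mathbf a(J)\bar\omega$, where $\omega=(d\mu,dQ/\jb Q)^T$.

\begin{lemma}\label{lem_comp}
Assume {\rm(H)}. There are smooth almost complex structures $J_1,J_2$ on $Y$ such that:
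\begin{itemize}
\item[(J1)] $\mathbf a(J_j)\in\ep\cS_*^{-\alpha}$, and $\mathbf a(J_j)$ vanishes for $s\le-\frac12$ and vanishes to infinite order on $G$;
\item[(J2)] $J_1$ and $J_2$ are integrable on $\cI$, and $J_1=J_2$ on $\cO$;
\item[(J3)] the curve $\tau\mapsto(0,\tau)$ is $J_j$-holomorphic.
\end{itemize}
Moreover, there are smooth maps $\beta_j:Z\to Y$ that are locally biholomorphic from $Z_j$ to $(Y,J_j)$, with $\beta_j=\gamma_j^+$ on $\pa Z$. They equal $\beta_0$ for $|\mu|\le e^{-1/2}$, they preserve the set $\{\mu\ne0\}$, and $\beta_j-\beta_0=O(\ep)$ in $C^2$ on compact sets.
\end{lemma}

Lemma \ref{lem_comp} is proved in Section 4. The next statement is the heart of the paper. It is proved in Section 3.

\begin{theorem}\label{thmJ}
If $J_1,J_2$ satisfy {\rm(J1)--(J3)} and $\ep$ is small enough, there is a small map $\Phi_0:(Y,J_1)\to(Y,J_2)$ which is holomorphic and which fixes every point of $\overline\cO\cup\{\mu=0\}$.
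\end{theorem}

To return to the potentials we need to recognize the discs $\beta_2(x,\cdot)$. For a smooth closed curve $\Gamma$ in $G$, define its action by
\[
\cA_j(\Gamma)=\oint_{\tilde\Gamma}e^{\lambda_j}\,\mathbf e(\vt)\cdot dx,
\]
where $\tilde\Gamma$ is any closed lift of $\Gamma$ by $\gamma_j^+$. This does not depend on the lift, because $X_j$ lies in the kernel of $d(e^{\lambda_j}\mathbf e\cdot dx)$.

\begin{lemma}\label{lem_disc}
{\rm(i)} $\cA_1=\cA_2$.

{\rm(ii)} For each $x\in\R^2$ there is $\delta(x)>0$, with $\delta(0)$ depending only on the family, such that the following holds. Let $c:\D\to Y$ be smooth and $J_2$-holomorphic, with $c(\pa\D)\subset G$ and $\cA_2(c|_{\pa\D})=0$. Suppose that $c$ is $\delta(x)$-close in $C^2$ to $\tau\mapsto\beta_2(x,u\tau)$ for some $|u|=1$. Then $c=\beta_2(x',\varphi(\cdot))$ for a point $x'$ and an automorphism $\varphi$ of $\D$.
\end{lemma}

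Lemma \ref{lem_disc} is proved in Section 5.

\subsection{Proof of Theorem \ref{thm}}

For $x\in\R^2$ consider the $J_2$-holomorphic disc $c_x=\Phi_0\circ\beta_1(x,\cdot)$. Since $\Phi_0$ fixes $G$, the boundary of $c_x$ is the curve $\gamma_1^+(x,\cdot)$. This curve has a lift with constant base point, so its actions $\cA_1$ and $\cA_2$ vanish. Since $\Phi_0$ fixes $\{\mu=0\}$, we have $c_x(0)=\beta_0(x,0)$. Consequently, if $c_x=\beta_2(x',\varphi(\cdot))$, then $\varphi(0)=0$ and $x'=x$.

Let $\mathcal X$ be the set of $x$ for which $c_x(\tau)\equiv\beta_2(x,u\tau)$ with some $|u|=1$. It is closed, and it is open by Lemma \ref{lem_disc}. By the same lemma it contains $0$, since $c_0$ is $O(\ep)$-close to $\beta_2(0,\cdot)$. Hence $\mathcal X=\R^2$.

Therefore $\gamma_1^+(x,\T)=\gamma_2^+(x,\T)$ for every $x$. In other words, the paths of $V_1$ and $V_2$ labelled by the same point of $G$ pass through the same points of the plane. The path through $x$ with tangent $\pm\mathbf e$ has curvature vector $(\mathbf e^\perp\cdot\nabla\lambda_j)\mathbf e^\perp$ there. It follows that $\nabla\lambda_1=\nabla\lambda_2$. Both functions vanish at infinity, so $V_1=V_2$.\hfill$\Box$

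\section{Uniqueness of the completed structure}

In this section we assume only (J1)--(J3). A map between open subsets of $Y$ is called holomorphic if it is smooth and $(J_1,J_2)$-holomorphic. Such maps obey the identity theorem on connected open sets, as one sees by restricting them to small $J_1$-holomorphic discs.

\subsection{Foliation by holomorphic planes}

\begin{lemma}\label{lem_leaf}
There are small maps $H_j:\C^2_{(z,\tau)}\to Y$ such that each $H_j(z,\cdot)$ is $J_j$-holomorphic, and $H_j(z,\tau)=(z,\tau)$ if $z=0$ or $|z|\ge e^{1/2}$. The $(1,0)$ forms of $H_j^*J_j$ are spanned by
\[
dz-A_j\,d\bar z,\qquad d\tau-B_j\,d\bar z,
\]
where $A_j\in\ep\cS^{-\alpha}$ and $B_j\in\ep\cS^{1-\alpha}$ are symbols in $\tau$, and $B_1-B_2\to0$ as $\tau\to\infty$.
\end{lemma}

Lemma \ref{lem_leaf} is proved in Section 5. We define
\[
\Phi_0=H_2\circ H_1^{-1},\qquad \pi=z\circ H_1^{-1}:Y\to\C .
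\]
The fibres of $\pi$ are called leaves. An open set $\cV\subset\C$ is \emph{good} if $\Phi_0$ is holomorphic on $\pi^{-1}(\cV)$ and is the identity on $\cO\cap\pi^{-1}(\cV)$. The set $\{|z|>e^{1/2}\}$ is good, and unions of good sets are good.

\subsection{A maximal extension of the identity}

Let $U$ be one of the two sets $U_\pm=\{|s|<1,\ |P\mp10|>1\}$. Near $U$ we compute distances and differentials in the local coordinates $(\theta,\log(P\mp10))$. We put $\varrho=|P\mp10|^{-\alpha}e^{s^2}$, so that $0<\varrho<3$ on $U$. The derivative $\pa_s$ is always taken at fixed $(\vt,P)$.

The Levi form of a real function $v$ is $\cL_v(\xi)=\Delta(v\circ c)(0)$, where $c$ is a $J_1$-holomorphic disc with $\pa_{\Re\tau}c(0)=\xi$. It is a quadratic form in $\xi$. It depends linearly on the first two derivatives of $v$ and smoothly on the $1$-jet of $J_1$.

\begin{lemma}\label{lem_psh}
There is a constant $C_1$ such that
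\[
\Psi[\Phi]=|d\Phi-\Id|^2+C_1\ep\varrho
\]
is $J_1$-plurisubharmonic for every holomorphic map $\Phi$ on an open subset of $U\cap\cI$ with $|\Phi-\Id|\le\frac1{10}$ and $|d\Phi-\Id|\le1$.
\end{lemma}

We call an open set $\Omega\subset U$ a \emph{lower set} if it contains $\cO\cap U$ and is stable, within $U$, under decreasing $s$ at fixed $(\vt,P)$. A holomorphic map $\Phi$ on a lower set, with values in the domain of our coordinates, is \emph{admissible} if it is the identity on $\cO\cap U$ and
\begin{equation}
\Psi[\Phi]\le(3C_1+1)\ep.\label{adm}
\end{equation}
The bound \eqref{adm} holds wherever $|d\Phi-\Id|^2\le\ep$. Conversely, it implies $|d\Phi-\Id|\le C\sqrt\ep$, and then integration in $s$ from $\cO$ gives
\begin{equation}
|\Phi-\Id|\le C\sqrt\ep\,d.\label{close}
\end{equation}

Lower sets are connected, and the intersection of two of them is a lower set. Hence admissible maps agree wherever both are defined, and there is a largest one, $\Phi:\Omega\to Y$. We put $K=U\setminus\Omega$.

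We shall enlarge $\Omega$ by means of the following remark. A \emph{box} is the product of an interval in $s$ and a ball in $(\vt,P)$. Suppose that a box $B\Subset U$ has its bottom in $\Omega$, and that $\Phi'$ is holomorphic on $B$, satisfies \eqref{adm}, and equals $\Phi$ near the bottom. Then
\begin{equation}
B\subset\Omega.\label{box}
\end{equation}
Indeed, $B\cap\Omega$ is connected and $B\cup\Omega$ is a lower set.

A smooth real function $v$ is a \emph{barrier} at $q$ if $\pa_sv(q)<0$ and $\cL_v(\xi)>0$ for all nonzero $\xi\in T_qY$ with $dv(\xi)=dv(J_1\xi)=0$. This condition is open in $q$, in the $2$-jet of $v$, and in the $1$-jet of $J_1$.

\begin{lemma}\label{lem_max}
If $v$ is a barrier at $q\in K$, then $v|_K$ does not have a local maximum at $q$.
\end{lemma}

The essential case is $q\in G$, where $J_1$ need not be integrable in any neighbourhood of $q$. Lemmas \ref{lem_psh} and \ref{lem_max} are proved in Section 6. In Section 7 we deduce from them the following result.

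\begin{lemma}\label{lem_cross}
Let $\cV$ be the exterior of a smooth curve that is $O(\ep)$-close in $C^1$ to a circle $\{|z|=r\}$, $1\le r\le e^{1/2}$. Suppose that $\cV$ is good, that $z_0\in\pa\cV$, and that the leaf $\pi^{-1}(z_0)$ meets $\cO$. Then $z_0$ has a good neighbourhood.
\end{lemma}

\subsection{Proof of Theorem \ref{thmJ}}

Fix $P\in\C$, and let $m=\Im P/\jb P$. On $\{|\mu|\ge\frac12\}$ the map $\mu\mapsto\pi(\mu,\mu P)$ is $O(\ep)$-close to the identity in $C^1$, uniformly in $P$. For $-\frac12\le\sigma\le-\frac12|m|$, let $\cV_\sigma$ be the image of $\{s<\sigma\}$ under this map.

The set $\cV_{-1/2}$ is good, so there is a largest $\sigma$ in this interval for which $\cV_\sigma$ is good. If $\sigma<-\frac12|m|$, then every leaf over the compact curve $\pa\cV_\sigma$ meets $\cO$, and Lemma \ref{lem_cross} contradicts the maximality of $\sigma$. Hence $\sigma=-\frac12|m|$. Taking the union over $P$, we find that $\pi(\cO)$ is good. In particular $\Phi_0$ fixes $\overline\cO$ pointwise.

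Now let $z\notin\pi(\cO)$. The plane $H_1(z,\C)$ misses $\cO$. So does its image $H_2(z,\C)$ under the bijection $\Phi_0$. The Nijenhuis tensor of $J_j$ vanishes on $\overline\cI\supset Y\setminus\cO$. Therefore, along these planes, the bracket
\[
[\pa_{\bar\tau},\,\pa_{\bar z}+A_j\pa_z+B_j\pa_\tau]=(\pa_{\bar\tau}A_j)\pa_z+(\pa_{\bar\tau}B_j)\pa_\tau
\]
is of type $(0,1)$. This forces $A_j(z,\cdot)$ and $B_j(z,\cdot)$ to be entire. By Liouville's theorem, $A_1=A_2=0$ and $B_1=B_2$ at this value of $z$. Thus $d\Phi_0$ is complex linear along this leaf too. Finally, $\Phi_0$ fixes $\{\mu=0\}$ by Lemma \ref{lem_leaf}.\hfill$\Box$

\section{Proof of Lemmas \ref{lem_data} and \ref{lem_comp}}

\begin{proof}[Proof of Lemma \ref{lem_data}]
We construct $\gamma_j^+$. The construction of $\gamma_j^-$ is symmetric.

We have $X_jx_\parallel=1+x_\perp\Theta_j=1+O(\ep)$ and $X_j|x|^2=2x_\parallel$. Hence every orbit crosses $\{x_\parallel=0\}$ exactly once, and the set $\{\nu\ge-\frac12\}$ is forward invariant. An orbit starting in this set satisfies $\jb{x(\sigma)}\asymp r(\sigma):=\jb x+\sigma$ for arclength $\sigma\ge0$.

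Differentiate the orbit one or more times with respect to its initial point, using the operators $\jb x\pa_x$ and $\pa_\vt$. By induction on the order, the derivatives $(\delta x,\delta\vt)$ satisfy
\[
|\delta x'|\le|\delta\vt|+C',\qquad
|\delta\vt'|\le C\ep r^{-1-\alpha}\big(r^{-1}|\delta x|+|\delta\vt|+C'\big),
\]
where only $C'$ depends on the order. Integrating and absorbing the terms with the factor $\ep$, we get $\delta x=O(r)$ and $\delta\vt=O(1)$. It follows that
\[
T_jf=\int_0^\infty f(x(\sigma),\vt(\sigma))\,d\sigma
\]
maps $\cS^k$ to $\cS^{k+1}$ on $\{\nu\ge-\frac12\}$ when $k<-1$. Also $X_jT_jf=-f$.

For $-1<k<0$ we use instead
\[
T_0f=\int_0^\infty\big(f(x+\sigma\mathbf e,\vt)-f(\sigma\mathbf e,\vt)\big)\,d\sigma .
\]
Splitting the integral at $\sigma=2\jb x$ shows that $T_0$ maps $\cS^k$ to $\cS^{k+1}$ on the same set. Moreover $X_1T_0f+f=\Theta_1\pa_\vt T_0f\in\ep\cS^{k-\alpha}$.

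Put $f_1=X_1x_\perp=-x_\parallel\Theta_1$ and $f_{n+1}=\Theta_1\pa_\vt T_0f_n$, so that $f_n\in\ep\cS^{-n\alpha}$. Stop at the first index $N$ with $N\alpha>1$, and define
\[
\theta_1^+=\vt+T_1\Theta_1,\qquad
P_1^+=x_\perp+\sum_{n<N}T_0f_n+T_1f_N,\qquad
\gamma_2^+=\gamma_1^++T_2X_2\gamma_1^+ .
\]
Then $X_j\gamma_j^+=0$. Since $X_2\gamma_1^+=(\Theta_2-\Theta_1)\pa_\vt\gamma_1^+$ and $\Theta_2-\Theta_1\in\ep\cS^{-2-\alpha}$, we obtain \eqref{data}. We extend $\gamma_j^+$ so that it is constant on orbits.

On $\{x_\parallel=0\}$, with coordinates $(\vt,x_\perp)$, the maps $\gamma_j^\pm$ are small. Hence their fibres are the orbits, and $\gamma_j^+=\Sigma_j\circ\gamma_j^-$ with small maps $\Sigma_j$.

Let $x_1,x_2$ be as in (H). At either end, after the time shift, $\ddot x_1-\ddot x_2=O(|t|^{-2-\alpha})$. Since $x_1-x_2\to0$, this gives $\dot x_1-\dot x_2=O(|t|^{-1-\alpha})$. By \eqref{data}, the value of $\gamma_1^\pm$ on the first orbit equals the value of $\gamma_2^\pm$ on the second. Therefore $\Sigma_1=\Sigma_2$.
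\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_comp}]
We mostly omit the index $j$.

\emph{Step 1: outgoing and incoming charts.} Multiply the functions in \eqref{data} by a cutoff in $\nu$ that equals $1$ for $\pm\nu\ge-\frac25$ and $0$ for $\pm\nu\le-\frac12$. Extend each resulting function $u$ to $s\ge0$ by Borel's formula
\[
\sum_{n\ge0}\chi(s/s_n)\frac{(is)^n}{n!}\pa_\vt^nu,
\]
where $\chi\in C_c^\infty(-1,1)$ equals $1$ near $0$. We let $s_n\le\frac12$ tend to zero fast enough, depending only on the family. The extension then stays in the same class $\ep\cS_*^k$. It is almost analytic, that is, its $\pa_{\bar\theta}$ derivative vanishes to infinite order at $s=0$. Adding these extensions to $\theta$ and to $x\cdot\mathbf e^\perp(\theta)$ gives maps
\[
\beta^\pm=(\theta^\pm,P^\pm):Z\to Y,
\]
which equal $\beta_0$ for $s\ge\frac12$.

In the same way, with cutoffs in $(s,\Im P/\jb{\Re P})$, extend $\Sigma$ to a small map $\tilde\Sigma$ of $Y$. It is the identity for $|s|\ge\frac12$, it is $J_0$-holomorphic to infinite order on $G$, and it is independent of $j$. Since it preserves $G$, it changes $(s,m)$ by $O(\ep d)$.

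On $\{|\nu|\le\frac25\}$ we have $\jb P\asymp\jb x$. There the maps $\tilde\Sigma^{-1}\beta^+$ and $\beta^-$ are almost analytic, obey the same symbol estimates, and agree at $s=0$. Their difference therefore vanishes to infinite order at $s=0$. We multiply this difference by a cutoff in $\nu$ and add it to $\beta^-$. All the above properties are kept, and now
\begin{equation}
\beta^+=\tilde\Sigma\circ\beta^-\qquad\text{on }\{|\nu|\le\tfrac15\}.\label{match}
\end{equation}
We define $\beta_j=\beta^+$ for $\nu\ge-\frac15$ and $\beta_j=\tilde\Sigma\circ\beta^-$ for $\nu\le\frac15$, with $\beta_j=\beta_0$ for $|\mu|\le e^{-1/2}$. On $\pa Z$ this map equals $\gamma_j^+$.

\emph{Step 2: factorization.} Write $\theta^\pm=\vt'+is'$ and $R=P^\pm-x\cdot\mathbf e^\perp(\theta^\pm)\in\ep\cS_*^{1-\alpha}$. Both $\theta^\pm$ and $R$ are real at $s=0$. Hence $s'/s-1\in\ep\cS_*^{-\alpha}$, and
\[
x'=x+\frac{\Re R}{\cosh s'}\,\mathbf e^\perp(\vt')-\frac{\Im R}{\sinh s'}\,\mathbf e(\vt')
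\]
satisfies $x'-x\in\ep\cS_*^{1-\alpha}$. By \eqref{flat},
\begin{equation}
\beta_j^\pm=\beta_0\circ\Lambda_j^\pm,\qquad\Lambda_j^\pm(x,\theta)=(x',\theta^\pm),\label{factor}
\end{equation}
and $\Lambda_j^\pm$ is a small pair of maps of $Z$.

Thus $\beta^\pm$ maps $Z_j$ diffeomorphically onto $\{|\mu|<1\}$. Let $I^\pm$ be the structure on $Y$ that is the push-forward of the structure of $Z_j$ on $\{|\mu|<1\}$, and is $J_0$ on $\{|\mu|\ge1\}$.

\emph{Step 3: estimates for $I^\pm$.} For $|\mu|\le e^{-1/2}$ we have $\beta^\pm=\beta_0$ and $\jb Q\asymp\jb x$. The formula for $\Xi_j$ gives $I^+=I^-$ and $\mathbf a(I^\pm)\in\ep\cS_*^{-\alpha}$ there. It also gives (J3).

Let $0<s\le1$ and $\pm\nu\ge-\frac25$. The $(0,1)$ vectors of $Z_j$ are spanned by
\[
W_1=\jb x\big(\mathbf e(\theta)\cdot\pa_x+\Theta_j(x,\theta)\pa_\vt\big),\qquad W_2=\pa_{\bar\theta}.
\]
Let $M$ be the matrix with rows $(W_n\theta^\pm,\jb x^{-1}W_nP^\pm)$, $n=1,2$. Let $M'$ be the same matrix with $\theta^\pm,P^\pm$ replaced by their complex conjugates.

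The first row of $M$ is almost analytic and vanishes at $s=0$. Therefore $M\in\ep s^N\cS_*^{-\alpha}$ for every $N$. The first row of $M'$ also vanishes at $s=0$, since $W_1$ is real there. Comparison with the zero potential gives
\[
M'\in\begin{pmatrix}s&0\\0&1\end{pmatrix}
\left[\begin{pmatrix}0&is^{-1}\sinh2s\\1&-\jb x^{-1}x\cdot\mathbf e(\bar\theta)\end{pmatrix}+\ep\cS_*^{-\alpha}\right].
\]
The Beltrami matrix in the coframe $(d\theta^\pm,dP^\pm/\jb x)$ is the transpose of $M'^{-1}M$. So it lies in $\ep s^N\cS_*^{-\alpha}$ for every $N$.

By \eqref{flat}, $cs\jb x\le\jb P\le C\jb x$, and each derivative $\pa_\vt$, $\pa_s$ or $\jb P\nabla_P$ on $Y$ costs at most a factor $1/s$. It follows that all derivatives of $\mathbf a(I^\pm)$ obey the bounds of $\ep\cS_*^{-\alpha}$ on $Y$, with an additional factor $s^N$ for any $N$, on the image of $\{\pm\nu\ge-\frac25\}$.

Formula \eqref{flat} also shows that a point with $0<s\le1$ and $\pm m\le d/10$ has a preimage under $\beta_0$ with $\pm\nu\ge-\frac16$. By \eqref{factor}, its preimages under $\beta^+$ and $\beta^-$ have $\pm\nu>-\frac15$. Hence $I^\pm$ is smooth across $s=0$ on $\{\pm m\le d/10\}$ and satisfies (J1) there.

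\emph{Step 4: gluing.} Put $J^+=I^+$ and $J^-=\tilde\Sigma_*I^-$. On $\{\pm m\le d/20\}$ the structure $J^\pm$ is integrable and satisfies (J1). On $\cO$ it is independent of $j$, since it equals $J_0$ or $\tilde\Sigma_*J_0$ there. By \eqref{match}, $J^+=J^-$ on $\{s>0,\ |m|\le d/20\}$.

Let $\chi$ now be a smooth function equal to $1$ on $(-\infty,-\frac1{30}]$ and to $0$ on $[\frac1{30},\infty)$. Define
\[
\mathbf a(J_j)=\chi(m/d)\,\mathbf a(J^+)+(1-\chi(m/d))\,\mathbf a(J^-).
\]
The derivatives of the cutoff grow like powers of $1/d$. These are absorbed by the vanishing to infinite order on $G$, so (J1) holds. The structure $J_j$ agrees locally with $J^+$ or $J^-$ outside the wedge $\{s\le0,\ |m|\le d/20\}$, and this wedge misses $\cI$. This proves (J2).

Finally, for $0<s\le\frac12$, the map $\beta_j$ sends $\{\pm\nu\ge0\}$ into the region where $J_j=J^\pm$. Hence $\beta_j$ is locally biholomorphic. Its other stated properties are clear from Step 1.
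\end{proof}

\section{Proof of Lemmas \ref{lem_disc} and \ref{lem_leaf}}

\begin{proof}[Proof of Lemma \ref{lem_disc}]
(i) For large $R$ we may lift $\Gamma$ by
\[
(\vt,P)\mapsto(\Lambda_j^+)^{-1}\big(P\mathbf e^\perp(\vt)+R\mathbf e(\vt),\vt\big).
\]
The two lifts differ by $O(R^{-\alpha})$ in $x$ and by $O(R^{-1-\alpha})$ in $\vt$, and so do their first derivatives. They have length $O(R)$, and $\lambda_1-\lambda_2=O(R^{-1-\alpha})$ on them. Hence $\cA_1(\Gamma)-\cA_2(\Gamma)=O(R^{-\alpha})$. Let $R\to\infty$.

(ii) We first lift $c$ to $Z$. Locally $\beta_2$ is $\beta_0\Lambda_2^+$ or $\tilde\Sigma\beta_0\Lambda_2^-$. By \eqref{flat}, the only singular operation in $\beta_0^{-1}$ is the quotient $x_\parallel=-\Im P/\sinh s$. Along $c$ (or $\tilde\Sigma^{-1}c$), numerator and denominator vanish on $\pa\D$, and the denominator has nonzero normal derivative. So the quotient is smooth. The local lifts agree by \eqref{match}. We obtain
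\[
c=\beta_2\circ\tilde c,\qquad\tilde c=(w,\mu):(\D,\pa\D)\to(Z,\pa Z),
\]
where $\tilde c$ is smooth and maps the interior holomorphically to $Z_2$. Moreover $\tilde c$ is as close as we wish in $C^1$ to $\tau\mapsto(x,u\tau)$ if $\delta(x)$ is small. For $x=0$ these estimates are uniform over the family. We choose $\delta(x)$ so that $\pa\D$ is positively parametrized by $\vt=\arg\mu$ and $|dw/d\vt|\le1$.

The form $dw-\mu^2d\bar w$ is of type $(1,0)$ on $Z_2$, so $w_{\bar\tau}=\mu^2\overline{w_\tau}$. Thus the Jacobian of $w$ is $|w_\tau|^2(1-|\mu|^4)\ge0$, and on the boundary $dw/d\vt=\rho e^{i\vt}$ with $\rho$ real. Write $\rho=\sum\rho_ne^{in\vt}$. Since the curve is closed, $\rho_{\pm1}=0$. By Stokes' formula the integral of the Jacobian is
\[
\pi\sum_{n\ne-1}\frac{|\rho_n|^2}{n+1}=\pi\Big(\rho_0^2-\sum_{n\ge2}\frac{2|\rho_n|^2}{n^2-1}\Big)\ge0 .
\]
If $w_0$ is the mean of $w$ on the boundary, it follows that
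\[
\frac1{2\pi}\int|w-w_0|^2d\vt=\rho_0^2+\sum_{n\ge2}\frac{2(n^2+1)}{(n^2-1)^2}|\rho_n|^2\le4\rho_0^2 .
\]
The action vanishes, that is, $\int e^{\lambda_2(w)}\rho\,d\vt=0$. Since $|\rho|\le1$ and $\nabla\lambda_2=O(\ep)$,
\[
e^{\lambda_2(w_0)}|\rho_0|\le\frac1{2\pi}\int|e^{\lambda_2(w)}-e^{\lambda_2(w_0)}|\,d\vt\le C\ep|\rho_0| .
\]
Hence $\rho_0=0$, the Jacobian vanishes identically, and $w$ is constant. Then $\mu$ is a holomorphic function of $\tau$ which restricts to a diffeomorphism of $\pa\D$. It is therefore an automorphism of $\D$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_leaf}]
A map $u:\C\to Y$ is $J_j$-holomorphic if and only if
\begin{equation}
u_{\bar\tau}=a_j(u)\overline{u_\tau},\qquad a_j\in\ep\begin{pmatrix}\cS_*^{-\alpha}&\cS_*^{-1-\alpha}\\ \cS_*^{1-\alpha}&\cS_*^{-\alpha}\end{pmatrix},\label{CR}
\end{equation}
where $a_j$ is the Beltrami matrix in the coframe $(d\mu,dQ)$.

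Let $\mathcal C^n_k$ be the space of functions whose $C^{n,1/2}$ norm on the disc of centre $\tau$ and radius $\jb\tau/2$, rescaled to unit size, is $O(\jb\tau^k)$. The operator $\pa_{\bar\tau}$ has a bounded right inverse $\mathcal C^0_{k-1}\to\mathcal C^1_k$ for $0<|k|<1$. For $k<0$ it is the Cauchy transform. For $k>0$ one subtracts from the Cauchy kernel its value at $\tau=0$.

For $j=1$ we put $u_1=(z,\tau)+(f,h)$. With these right inverses, \eqref{CR} becomes a fixed point equation on the unit ball of $\mathcal C^1_{-\alpha}\times\mathcal C^1_{1-\alpha}$. The map involved has size $O(\ep)$ and Lipschitz constant $O(\ep)$. So it has a unique fixed point, of norm $O(\ep)$.

For $j=2$ we put $u_2=u_1+(f',h')$, with $(f',h')$ in the unit ball of $\mathcal C^1_{-1+\alpha/2}\times\mathcal C^1_{-\alpha/2}$. The equation is
\[
\pa_{\bar\tau}(f',h')=(a_2-a_1)(u_1)\overline{\pa_\tau u_1}+\big[a_2(u_2)\overline{\pa_\tau u_2}-a_2(u_1)\overline{\pa_\tau u_1}\big].
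\]
The two components of the first term have orders $(-2-\alpha,-1-\alpha)$. Those of the bracket have orders $(-2-\frac\alpha2,-1-\frac\alpha2)$, and the bracket has Lipschitz constant $O(\ep)$. So this is again a contraction.

Set $H_j(z,\tau)=u_j(\tau)$. The fixed points depend smoothly on $z$, and their $z$ derivatives are $O(\ep)$ in the same spaces. Schauder estimates on the rescaled discs bound the higher $\tau$ derivatives. Since $\alpha<\frac12$, both maps $H_j$ are small. The fixed points vanish for $z=0$ by (J3), and for $|z|\ge e^{1/2}$ by (J1).

The pull-backs by $H_j$ of the two $(1,0)$ forms defined by $a_j$ annihilate $\pa_{\bar\tau}$. They can be written
\[
(1+p_{11})dz+p_{12}\,d\tau+p_{13}\,d\bar z,\qquad p_{21}\,dz+(1+p_{22})d\tau+p_{23}\,d\bar z .
\]
The coefficients $p_{nl}$ are $O(\ep)$. Their orders, and the orders of their differences between $j=1$ and $j=2$, are respectively
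\[
\begin{pmatrix}-\alpha&-1-\alpha&-\alpha\\1-\alpha&-\alpha&1-\alpha\end{pmatrix},\qquad
\begin{pmatrix}\frac\alpha2-1&\frac\alpha2-2&\frac\alpha2-1\\-\frac\alpha2&-1-\frac\alpha2&-\frac\alpha2\end{pmatrix}.
\]
Solving $(1+p_{11})A+p_{12}B=-p_{13}$ and $p_{21}A+(1+p_{22})B=-p_{23}$ gives the stated classes for $A_j$ and $B_j$. It also gives $A_1-A_2=O(\jb\tau^{\alpha/2-1})$ and $B_1-B_2=O(\jb\tau^{-\alpha/2})$.
\end{proof}

\section{Proof of Lemmas \ref{lem_psh} and \ref{lem_max}}

\subsection{Preliminary results}

Besides the Newlander--Nirenberg theorem, we use three known local results.
\begin{itemize}
\item \emph{Levi's theorem} \cite{Ho}. A function holomorphic on the concave side of a strictly pseudoconvex hypersurface in $\C^2$ extends holomorphically across it.
\item \emph{Lewy's theorem} \cite{Bo,Ho}. A smooth CR function on a smooth strictly pseudoconvex hypersurface in $\C^2$ extends locally to a holomorphic function on the convex side, smooth up to the hypersurface.
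\item \emph{The theorem of Catlin and Hanges--Jacobowitz} \cite{Ca,HJ}. If an almost complex structure is smooth up to the boundary of a smooth domain and integrable in the domain, then near a strictly pseudoconvex boundary point it has holomorphic coordinates that are smooth up to the boundary.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lem_psh}]
In our coordinates $J_j-J_0$ and its derivatives are $O(\ep\varrho)$. Let $M=d\Phi$. Differentiate the identity $MJ_1=J_2(\Phi)M$ and use the symmetry of second derivatives. For any vector $\xi$ we get
\[
\pa_{J_1\xi}M-J_2\,\pa_\xi M=R(\xi).
\]
Here $R$ is linear in $\xi$ and is a smooth function of the point, of $\Phi$ and of $M$. It is $O(\ep\varrho)$ together with its first derivatives in these arguments.

Restrict this to a $J_1$-holomorphic disc $c(\tau_1+i\tau_2)$ with a given unit tangent and with bounded second derivatives at $0$. We get $\pa_2M-J_2\pa_1M=R(\pa_1c)$. Applying $\pa_2+J_2\pa_1$ gives $|\Delta M|\le C\ep\varrho(1+|\nabla M|)$ at $0$. Hence
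\[
\Delta|M-\Id|^2\ge2|\nabla M|^2-C\ep\varrho(1+|\nabla M|)\ge-C'\ep\varrho .
\]
A direct computation gives $\cL_\varrho(\xi)\ge c\varrho|\xi|^2$ for $J_0$, and so also for $J_1$ with a smaller $c>0$. Take $C_1=C'/c$.
\end{proof}

\subsection{Proof of Lemma \ref{lem_max} away from $G$}\label{off}

Suppose that $v|_K$ has a local maximum at $q\notin G$. Near $q$, the map $\Phi$ is defined and Lipschitz on $\{v>v(q)\}$, so it has a limit $q'$ at $q$. Since $q\notin\cO$, we have $s+|m|\ge d/3>0$ at $q$. By \eqref{close}, both $q$ and $q'$ lie in $\cI$. We take holomorphic coordinates at these points. By Levi's theorem, $\Phi$ extends from $\{v>v(q)\}$ to a holomorphic map $\Phi'$ near $q$.

Choose the coordinates at $q$ so that $\{v\le v(q)\}$ is strictly convex. Small discs of a fixed radius, parallel to the complex tangent at $q$ and with centres close to $q$, have their boundaries in $\{v>v(q)\}$. By Lemma \ref{lem_psh} and the maximum principle, $\Phi'$ satisfies \eqref{adm} near $q$. Since $\pa_sv<0$, a small thin box about $q$ has its bottom in $\{v>v(q)\}$. By \eqref{box} we get $q\in\Omega$, a contradiction.

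\subsection{Proof of Lemma \ref{lem_max} on $G$}

Suppose that $v|_K$ has a local maximum at $q\in G$. By subtracting the fourth power of the distance to $q$, we make the maximum strict. For small $c>0$, the function $v+c|m|$ then has a local maximum on $K$ at a point $p$ close to $q$. If $p\notin G$, one of the barriers $v\pm cm$ has a local maximum on $K$ at $p$, contrary to Section \ref{off}. So $p\in G$. We shall show that $p\in\Omega$, which is a contradiction.

We use the coordinates
\[
\zeta=\xi+iy=\big(\theta-\theta(p),\ (P-P(p))/\jb{P(p)}\big).
\]
Then $G=\{y=0\}$, $s=y_1$ and $m=y_2(1+o(1))$. Near $p$ the set $\cI$ contains $\{y_1>-\frac34|y_2|\}$, and the points of $K$ satisfy
\begin{equation}
y_1\ge-\tfrac23|y_2|,\qquad y_1\ge\ell_0(\xi)+ay_2+c_0|y_2|-o(|\zeta|).\label{first}
\end{equation}
Here $\ell_0$ is linear, $a\in\R$ and $c_0>0$. The first inequality holds because $K$ misses $\cO$. The second expresses the maximum at $p$.

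\emph{Step 1: near $p$, the set $K$ lies in a convex wedge with edge $G$.} Let $b_\pm\in[-\frac23,\infty]$ be the supremum of the numbers $b$ such that $y_1\ge b|y_2|$ on $K\cap\{\pm y_2\ge0\}$ in some neighbourhood of $p$. We claim that
\begin{equation}
b_++b_->0.\label{convex}
\end{equation}

Suppose not. Then $b_\pm$ are finite, and $b_+\le a$ or $b_-\le-a$. By the symmetry $\zeta_2\mapsto-\zeta_2$ we may assume $b_+\le a$. Replace $\zeta_1$ by $\zeta_1-b_+\zeta_2$, and dilate the coordinates by a large factor. By \eqref{first}, there is a fixed $\rho\in(0,\frac14)$ such that $K$ misses the ball of radius $4\rho$ about $(0,i/2)$ for all large dilations. Given $\eta>0$, a large enough dilation also ensures that, on $\{|\zeta|\le10\}$,
\begin{equation}
K\cap\{y_2\ge0\}\subset\{y_1\ge-\eta y_2\},\qquad\|J_1-J_0\|_{C^1}\le\eta.\label{dil}
\end{equation}

Let $g_0$ be the positive Green function of the half disc $\{|\zeta_2|<1,\ y_2>0\}$ with pole $i/2$. By reflection it is smooth up to the boundary. Set
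\[
g=g_0+\delta(2y_2^2-\xi_2^2-3y_2),
\]
where $\delta\in(0,1)$ is so small that $\pa_{y_2}g(0)>0$. Then $\Delta g=2\delta$ away from the pole, $g(0)=0$, $g\le0$ on the diameter, and $g\le-\delta$ on the arc. Consider the compact set
\[
\mathcal R=\{|\xi_1|\le\rho,\ |y_1|\le\rho,\ |\zeta_2|\le1,\ y_2\ge0,\ |\zeta_2-i/2|\ge\rho\}.
\]
Put $N=(1+\max_{\mathcal R}g)/\rho^2$ and $\kappa=1/(4N\rho)$, and define
\[
u=-y_1+\kappa\big(g(\zeta_2)-N\Re\zeta_1^2\big)=-y_1+\kappa Ny_1^2+\kappa(g-N\xi_1^2).
\]
This is a barrier on $\mathcal R$ for $J_0$. Hence it is one for $J_1$ if $\eta$ is small. We also take $\eta<\min(\rho,\kappa\delta/2)$.

We check that $u\le0$ on $K\cap\pa\mathcal R$. The set $K$ misses the faces $y_1=-\rho$ and $|\zeta_2-i/2|=\rho$. On the remaining faces, \eqref{dil} gives:
\begin{itemize}
\item $u\le-\frac34\rho+\kappa\max g<0$ where $y_1=\rho$;
\item $u\le2\eta-\kappa<0$ where $|\xi_1|=\rho$;
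\item $u\le2\eta-\kappa\delta<0$ where $|\zeta_2|=1$;
\item $u\le0$ where $y_2=0$, since $y_1\ge0$ there.
\end{itemize}
The interior of $\mathcal R$ misses $G$. So Section \ref{off} gives $u\le0$ on $K\cap\mathcal R$.

At the points of $K$ with $\xi=0$, $|y|$ small and $y_2\ge0$, this yields $y_1\ge\kappa g(iy_2)\ge c_1y_2$ with $c_1>0$. The argument applies with the same constants after translating $\mathcal R$ and $u$ by any real vector of length at most $\rho$. Thus $y_1\ge c_1y_2$ on $K\cap\{y_2\ge0\}$ in a full neighbourhood of $p$. In the original coordinates this reads $y_1\ge(b_++c_1)y_2$, which contradicts the definition of $b_+$. This proves \eqref{convex}.

We return to the original coordinates. By \eqref{convex}, we can choose slopes in $[-\frac23,\frac7{10}]$, with positive sum, that are valid on the two sides. Hence near $p$
\begin{equation}
K\subset\{\ell(y)\ge c_2|y_2|\},\qquad \ell(y)=y_1-a'y_2,\qquad|a'|<\tfrac34,\quad c_2>0.\label{wedge}
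\end{equation}

\emph{Step 2: $\Phi$ is tangent to the identity to infinite order.} Let $F=\Phi-\Id$, in the coordinates $\zeta$. By \eqref{wedge}, $F$ is defined near $p$ on the open cone $\{\ell<c_2|y_2|\}$. There $dF$ is bounded and $F=O(|y|)$. By (J1), $\bar\pa F=O(|y|^n)$ for every $n$.

Let $\xi$ be a small real vector, and let $y$ be a unit vector in the closed cone $\mathcal K=\{\ell\le c_2|y_2|/2\}$. On a small fixed disc define $f(\tau)=F(\xi+\tau y)$ for $\Im\tau>0$, and $f=0$ otherwise. Then $f$ is Lipschitz and $|f_{\bar\tau}|\le C_n|\tau|^n$. Let $f_n$ be $\tau^n$ times the Cauchy transform of the bounded function $f_{\bar\tau}/\tau^n$. Then $f_n=O(|\tau|^n)$. The function $f-f_n$ is holomorphic and bounded, and it is $O(|\tau|^n)$ in the lower half disc. By the Schwarz lemma, $f=O(|\tau|^n)$, uniformly in $\xi$ and $y$.

So $F=O(|y|^n)$ on $\mathcal K$ for every $n$, and likewise on a slightly larger cone. Interior elliptic estimates on balls of radius $c|y|$ bound each derivative of $F$ by a power of $1/|y|$. By interpolation, all derivatives of $F$ are $O(|y|^n)$ on $\mathcal K$ for every $n$.

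\emph{Step 3: extension to the wedge.} Near $p$ consider the domains
\[
D'=\{\ell(y)>2|y|^2\}\subset D=\{\ell(y)>|y|^2\}\subset\cI .
\]
Their boundaries contain $G$. They are strictly pseudoconvex at $p$ for $J_0$, and hence, by (J1), for $J_1$ and $J_2$. Near $p$ the complement of $D'$ lies in $\mathcal K$. By Step 2, $\Phi$ is smooth on this complement, including along $G$, and it maps $\pa D'\setminus G$ into $D$.

The theorem of Catlin and Hanges--Jacobowitz gives $J_j$-holomorphic coordinates $h_j$ on $\overline D$ near $p$. We extend them to smooth local diffeomorphisms. The map $h_2\Phi h_1^{-1}$ is smooth on the strictly pseudoconvex hypersurface $h_1(\pa D')$. It is CR away from $h_1(G)$, hence everywhere by continuity. By Lewy's theorem it has a holomorphic extension $\tilde f$ to $h_1(D')$ near $h_1(p)$, smooth up to the boundary.

Put $\Phi'=h_2^{-1}\tilde fh_1$ on $\overline{D'}$ near $p$. By boundary uniqueness for holomorphic functions, $\Phi'=\Phi$ near $\pa D'\setminus G$. By continuity, $\Phi'-\Id$ vanishes to infinite order on $G$. Therefore $\Phi'$ maps $D'$ into $D$ near $p$, and so it is $(J_1,J_2)$-holomorphic.

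Together with $\Phi$ on the complement of $D'$, the map $\Phi'$ defines a holomorphic map on a full neighbourhood of $p$. Its differential at $p$ is the identity, so it satisfies \eqref{adm} near $p$. By \eqref{box}, $p\in\Omega$. Lemma \ref{lem_max} is proved.\hfill$\Box$

\section{Proof of Lemma \ref{lem_cross}}

Let $L=\pi^{-1}(z_0)$. This leaf lies in $\{|s|<\frac34\}$. Since $H_1$ is small, the function $P$ maps $L$ diffeomorphically onto $\C$. Hence $L\cap U_\pm$ is connected.

Let $U$ be one of $U_\pm$. We have $\pa_s\pi=-\pi+O(\ep)$ on $U$, so $(\cO\cup\pi^{-1}(\cV))\cap U$ is a lower set. The map equal to the identity on $\cO$ and to $\Phi_0$ on $\pi^{-1}(\cV)$ is admissible, because $d\Phi_0-\Id=O(\ep)$. Thus $K$ misses $\pi^{-1}(\cV)$, and $\Phi=\Phi_0$ on $\pi^{-1}(\cV)\cap U$. From now on we use the coordinates $(z,\tau)$ given by $H_1$.

\emph{Step 1: barriers along $L$.} Choose a disc $\{|z-z_*|<r_*\}\subset\cV$ whose closure meets $\pa\cV$ only at $z_0$, and put $\phi(z)=|z-z_*|^{-2}-r_*^{-2}$. Then $\phi(z_0)=0$ and $\phi<0$ on $K\setminus L$. For $z$ near $z_0$ we have $\Delta\phi>0$ and $\pa_s\phi\le-c<0$.

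Consider $v=\phi(z)+\kappa g(\tau)$ with $\kappa>0$ small. Derivatives of $g$ are taken in the coordinate $\tau$ on bounded sets and in the coordinate $\log\tau$ near infinity. We assume that the first and second derivatives are bounded.

In these coordinates $J_1-J_0=O(\jb\tau^{-\alpha})$ in $C^1$. The Levi forms for $J_1$ and $J_0$ agree on vectors tangent to the leaves. Therefore, for $\xi=(\xi_z,\xi_\tau)$,
\[
\cL_v(\xi)\ge\Delta\phi\,|\xi_z|^2+\kappa\Delta g\,|\xi_\tau|^2-C\jb\tau^{-\alpha}|\xi_z||\xi| .
\]
The leaves are holomorphic, so $(J_1\xi)_z=i\xi_z+O(\ep|\xi_z|)$. Hence the equations $dv(\xi)=dv(J_1\xi)=0$ imply $|\xi_z|\le C\kappa|\nabla g||\xi|$. It follows that $v$ is a barrier, for $z$ near $z_0$ and all small $\kappa$, provided that
\begin{equation}
\Delta g>C_2\jb\tau^{-\alpha}|\nabla g|.\label{sub}
\end{equation}
The constant $C_2$ does not depend on $g$.

\emph{Step 2: $K$ misses $L$.} Suppose that $\{z_0\}\times\{|\tau-\tau_0|\le R\}\subset U$ and $(z_0,\tau_0)\notin K$. Choose $r$ so small that $K$ misses $\{|z-z_0|\le r,\ |\tau-\tau_0|\le r\}$. On the region $\{|z-z_0|\le r,\ r\le|\tau-\tau_0|\le R\}$ take
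\[
g=|\tau-\tau_0|^{-n}-R^{-n}.
\]
This satisfies \eqref{sub} for large $n$. For small $\kappa$ we have $v\le0$ at the points of $K$ on the boundary of the region. By Lemma \ref{lem_max}, $v\le0$ at all points of $K$ in the region. Hence $(z_0,\tau)\notin K$ for $|\tau-\tau_0|<R$. By connectedness, $K$ either contains $L\cap U$ or misses it.

Write $K_\pm,\Phi_\pm$ for the objects attached to $U_\pm$. Since $L$ meets $\cO$, one of the sets $K_\pm$, say $K_+$, misses $L$. Let $q\in L\cap U_+\cap U_-$. By continuity, $\Phi_+$ and $\Phi_0$ have the same $1$-jet at $q$. So near $q$ the map $\Phi_+$ satisfies the bound \eqref{adm} for $U_-$ as well. A small thin box about $q$ has its bottom in $\pi^{-1}(\cV)$, and \eqref{box} gives $q\notin K_-$. Hence $K_-$ also misses $L$.

\emph{Step 3: uniformity at infinity.} On $\{|\tau|\ge R\}$ take
\[
g=1+|\tau|^{-\alpha}-\eta\log|\tau|,\qquad0<\eta\le R^{-\alpha}.
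\]
In the coordinate $\log\tau$ we have $\Delta g=\alpha^2|\tau|^{-\alpha}$ and $|\nabla g|\le2R^{-\alpha}$. So \eqref{sub} holds for a fixed large $R$.

By Step 2, we can choose $r$ so that $K$ misses $\{|z-z_0|\le r,\ |\tau|=R\}$. Since $g\le2$, we can then choose $\kappa$, independently of $\eta$, so that $v$ is a barrier and $v\le0$ on $K\cap\{|z-z_0|=r\}$. Also $v\to-\infty$ as $\tau\to\infty$. Lemma \ref{lem_max} gives $v\le0$ on $K\cap\{|z-z_0|\le r,\ |\tau|\ge R\}$. Letting $\eta\to0$, we get $\phi\le-\kappa$ on this set.

Together with Step 2, this shows that there is a disc $\mathcal B$ about $z_0$ such that $K_\pm$ misses $\pi^{-1}(\mathcal B)\cap\{|P\mp10|\ge2\}$. The maps $\Phi_+$ and $\Phi_-$ agree on their common domain, which is connected. They therefore define a holomorphic map $\hat\Phi$ on $\pi^{-1}(\mathcal B)$. It is the identity on $\cO\cap\pi^{-1}(\mathcal B)$, and it equals $\Phi_0$ over $\mathcal B\cap\cV$.

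\emph{Step 4: $\hat\Phi=\Phi_0$.} Write $H_2^{-1}\hat\Phi H_1(z,\tau)=(z',\tau')$. By \eqref{close}, $z'$ is bounded and $\jb{\tau'}\asymp\jb\tau$. For fixed $z$ we have $z'_{\bar\tau}=A_2\overline{z'_\tau}$ with $|A_2|\le\frac12$. So $z'$ is independent of $\tau$, by Liouville's theorem for quasiregular maps. Then $\tau'$ is entire in $\tau$, and
\[
z'=z'(z),\qquad\tau'=a(z)\tau+b(z),\qquad a\ne0,
\]
with smooth functions $z',a,b$ on $\mathcal B$. On $\mathcal B\cap\cV$ they equal $z,1,0$.

Let $W=\pa_{\bar z}+A_1\pa_z+B_1\pa_\tau$. Since $\hat\Phi$ is holomorphic,
\[
Wz'=A_2(z',\tau')\,W\overline{z'},\qquad W\tau'=B_2(z',\tau')\,W\overline{z'} .
\]
Letting $\tau\to\infty$ in the first equation gives $z'_{\bar z}=0$. Hence $z'=z$ on $\mathcal B$. The second equation becomes
\[
\tau(a_{\bar z}+A_1a_z)+b_{\bar z}+A_1b_z+aB_1(z,\tau)=B_2(z,a\tau+b).
\]
Dividing by $\tau$ and letting $\tau\to\infty$ gives $a_{\bar z}=0$, so $a=1$. Then, by Lemma \ref{lem_leaf},
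\[
b_{\bar z}=\lim_{\tau\to\infty}\big(B_2(z,\tau+b)-B_1(z,\tau)\big)=0,
\]
so $b=0$. Thus $\hat\Phi=\Phi_0$, and $\mathcal B$ is good.\hfill$\Box$

\begin{thebibliography}{BMP2}

\bibitem[AL]{AL} S. Alexakis and M. Lassas, Lens rigidity in 2D: The reconstruction of a Riemann surface from its geodesic lengths, arXiv:2510.27085.

\bibitem[Bo]{Bo} A. Boggess, \emph{CR Manifolds and the Tangential Cauchy--Riemann Complex}, CRC Press, 1991.

\bibitem[BMP1]{BMP1} J. Bohr, F. Monard and G. P. Paternain, Local and global blow downs of transport twistor space, arXiv:2403.05985.

\bibitem[BMP2]{BMP2} J. Bohr, F. Monard and G. P. Paternain, Biholomorphism rigidity for transport twistor spaces, arXiv:2410.06359.

\bibitem[BP]{BP} J. Bohr and G. P. Paternain, The transport Oka--Grauert principle for simple surfaces, \emph{J. \'Ec. polytech. Math.} 10 (2023).

\bibitem[Ca]{Ca} D. Catlin, A Newlander--Nirenberg theorem for manifolds with boundary, \emph{Michigan Math. J.} 35 (1988), 233--240.

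\bibitem[DG]{DG} J. Derezi\'nski and C. G\'erard, \emph{Scattering Theory of Classical and Quantum $N$-Particle Systems}, Springer, 1997.

\bibitem[GN]{GN} M. L. Gerver and N. S. Nadirashvili, Inverse problem of mechanics at high energies, \emph{Comput. Seismology} 15 (1983), 118--125.

\bibitem[GrN]{GrN} P. G. Grinevich and R. G. Novikov, Transparent potentials at fixed energy in dimension two. Fixed-energy dispersion relations for the fast decaying potentials, \emph{Comm. Math. Phys.} 174 (1995), 409--446.

\bibitem[Gr]{Gr} M. Gromov, Pseudo holomorphic curves in symplectic manifolds, \emph{Invent. Math.} 82 (1985), 307--347.

\bibitem[GMT]{GMT} C. Guillarmou, M. Mazzucchelli and L. Tzou, Asymptotically Euclidean metrics without conjugate points are flat, arXiv:1909.01488.

\bibitem[HJ]{HJ} N. Hanges and H. Jacobowitz, A remark on almost complex structures with boundary, \emph{Amer. J. Math.} 111 (1989), 53--64.

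\bibitem[HT]{HT} N. Hanges and F. Treves, Propagation of holomorphic extendability of CR functions, \emph{Math. Ann.} 263 (1983), 157--177.

\bibitem[He]{He} I. W. Herbst, Classical scattering with long range forces, \emph{Comm. Math. Phys.} 35 (1974), 193--214.

\bibitem[Ho]{Ho} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem[Jo1]{Jo1} A. Jollivet, Inverse scattering at high energies for the multidimensional Newton equation in a long range potential, \emph{Asymptot. Anal.} (2014), doi:10.3233/ASY-141244.

\bibitem[Jo2]{Jo2} A. Jollivet, Inverse scattering at fixed energy for the multidimensional Newton equation in short range radial potentials, arXiv:1210.6552.

\bibitem[LM]{LM} C. LeBrun and L. J. Mason, Zoll manifolds and complex surfaces, \emph{J. Differential Geom.} 61 (2002), 453--535.

\bibitem[MSU]{MSU} F. Monard, P. Stefanov and G. Uhlmann, The geodesic ray transform on Riemannian surfaces with conjugate points, \emph{Comm. Math. Phys.} 337 (2015), 1491--1513.

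\bibitem[Ni]{Ni} F. Nicoleau, Inverse semiclassical scattering at fixed energy, arXiv:2609.02175.

\bibitem[No]{No} R. G. Novikov, Small angle scattering and X-ray transform in classical mechanics, \emph{Ark. Mat.} 37 (1999), 141--169.

\bibitem[SUV]{SUV} P. Stefanov, G. Uhlmann and A. Vasy, Boundary rigidity with partial data, \emph{J. Amer. Math. Soc.} 29 (2016), 299--332.

\end{thebibliography}

\end{document}
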